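# Exact controllability of the bilinear heat equation on every compact network with one scalar control

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cannarsa, Duca and Urbani proved local exact controllability to eigensolutions for the bilinear heat equation on compact graphs whose spectrum is simple and polynomially separated. We remove every spectral assumption, for a dense class of Hölder control potentials. With one scalar control, on any compact connected graph and in any time, an initial state can be steered exactly to the ground state solution if and only if its positive part is nonzero. Local exact controllability holds for every eigensolution of full support. The same results hold on smooth bounded domains in dimensions two and three, where the linearized system is never null controllable. For general bounded control operators, we also weaken the best known gap and coupling conditions on graphs.

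## 1. Introduction and results

Let $\Omega$ be one of the following.

- **Graph case:** a compact connected metric graph, with Neumann–Kirchhoff conditions at internal vertices and a Dirichlet or Neumann condition at each external vertex.
- **Domain case:** a smooth bounded connected domain in $\mathbb R^2$ or $\mathbb R^3$, with Dirichlet or Neumann conditions.

Let $A=-\Delta$ on $L^2(\Omega;\mathbb R)$, whose norm is $\|\cdot\|$. Denote the eigenvalues by $\lambda_1\le\lambda_2\le\cdots$, and fix an orthonormal eigenbasis $(\phi_k)$ with $\phi_1>0$ a.e. For a bounded operator $B$, consider
$$\partial_t\psi+A\psi+u(t)B\psi=0,\qquad \psi(0)=\psi_0,\qquad u\in L^\infty(0,T;\mathbb R).\tag{1}$$

Let $A\phi=\lambda\phi$ and $\|\phi\|=1$. We say that $\psi_0$ is *controllable to $\phi$ in time $T$* if some control gives $\psi(T)=e^{-\lambda T}\phi$.

We say that $\phi$ has *full support* if $\phi\ne0$ a.e. This always holds on a domain. On a graph it means that $\phi$ does not vanish identically on any edge, and it always holds for $\phi_1$.

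### Previous results

- Alabau-Boussouira, Cannarsa and Urbani [1] proved local controllability to $\phi_j$ in any time. They assume a uniform gap for $\sqrt{\lambda_k}$ and a polynomial lower bound on $|\langle B\phi_j,\phi_k\rangle|$.
- Cannarsa, Duca and Urbani [2, Theorem 1.1] extended this to graphs with $\sqrt{\lambda_{k+1}}-\sqrt{\lambda_k}\ge ck^{-p}$. They verify this gap for particular graphs under arithmetic conditions on the edge lengths. For multiple eigenvalues they control only an invariant subspace. Their semi-global results need large time.
- Buffe and Duca [3] allow $\lambda_{k+1}-\lambda_k\ge e^{-c\sqrt{\lambda_k}}$ and $|\langle B\phi_j,\phi_k\rangle|\ge e^{-C\lambda_k^{1-\delta}}$. They need simple spectrum and a Weyl exponent below $5/8$, which excludes the Laplacian in dimension at least two.
- Duca, Pozzoli and Urbani [4] proved small-time global exact controllability to the ground state on the circle, from positive $H^3$ data, with five controls. They allow a nonlinearity. In higher dimension their result is approximate.
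- Beauchard and Marbach [5] designed a parabolic system in which quadratic terms recover infinitely many directions lost by linearization, using controls in a negative Sobolev space. Beauchard, Marbach and Perrin [6] obtained a positive quadratic result for a one-dimensional Schrödinger equation.

### New results

In Section 4 we construct a function $w\in\bigcap_{\alpha<1}C^{0,\alpha}(\overline\Omega)$ that depends only on $\Omega$ and its boundary conditions. In Theorems 1 and 2, $B$ is multiplication by
$$\mu=\mu_0+aw,\qquad \mu_0\text{ any Lipschitz function on }\overline\Omega,\quad a\ne0.\tag{2}$$
Such potentials are dense in $C(\overline\Omega)$. They approximate each Lipschitz potential in every $C^{0,\alpha}$ with $\alpha<1$.

**Theorem 1.** *Suppose $\mu$ has no zero in $\overline\Omega$, and let $T>0$.*

*(a) Let $\phi$ be any normalized eigenfunction of full support. Every $\psi_0\in L^2$ with $\psi_0\phi>0$ a.e., in particular $\phi$ itself, has an $L^2$-neighbourhood of states controllable to $\phi$ in time $T$.*

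*(b) A state $\psi_0\in L^2$ is controllable to $\phi_1$ in time $T$ if and only if $\psi_0^+\neq0$.*

The next theorem gives small controls and needs no sign condition.

**Theorem 2.** *Let $\phi$ have full support. Suppose that the orthogonal projection of $\mu\phi$ onto $\ker(A-\lambda)$ is $b\phi$, with $b\ne0$. (For simple $\lambda$, this just says $\int\mu\phi^2\ne0$.) Then, for all $T>0$ and $0<\sigma<1/2$, every $\psi_0$ close enough to $\phi$ is controllable to $\phi$ in time $T$, with*
$$\|u\|_\infty\le\|\psi_0-\phi\|^\sigma.\tag{3}$$

Neither theorem assumes anything about edge lengths, gaps or multiplicities. To my knowledge, they are also the first results giving exact controllability of (1) from an open set of data in dimension two or three.

The third theorem contains [2, Theorem 1.1] and the graph case of the bilinear result of [3].

**Theorem 3.** *Let $\Omega$ be a compact graph, not necessarily connected. Let $B$ be any bounded operator and let $j\ge1$. Suppose that, for all $k$,*
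$$\lambda_{k+1}-\lambda_k\ge e^{-\varpi(\lambda_k)},\qquad|\langle B\phi_j,\phi_k\rangle|\ge e^{-\varpi(\lambda_k)},$$
*where $\varpi:[0,\infty)\to[0,\infty)$ is nondecreasing and $\int_1^\infty\varpi(\nu)\nu^{-2}d\nu<\infty$. Then the conclusion of Theorem 2 holds for $\phi=\phi_j$ and every $0<\sigma<1$.*

For example, $\varpi(\nu)$ may grow like $\nu/\log^2\nu$.

### Sharpness and scope

1. *The gap hypothesis of [2] cannot be deleted for arbitrary $B$.* Let $B=\langle\cdot,\phi_j\rangle\sum_k k^{-1}\phi_k$, which satisfies the coupling hypothesis of [2]. Any multiple eigenspace contains a mode orthogonal to the range of $B$, and that mode evolves freely.

2. *The exponent $1/2$ cannot be exceeded when some eigenvalue is multiple.* In that case there is a unit eigenfunction $\xi\perp\mu\phi$. By (6) below, controlling $\phi+\varepsilon\xi$ requires $\|u\|_\infty\ge c\sqrt\varepsilon$. In particular, the linearized system is not null controllable. On domains it never is, by Müntz's theorem, since $\sum_{k\ge2}1/\lambda_k=\infty$.

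3. *Theorem 1(b) fails if $\mu$ changes sign.* Choose a nonzero test function $g$ with $\int\mu g^2=0$. Solutions starting at $R\phi_1$, $R>0$, satisfy $\frac d{dt}\int g^2\log\psi\ge-\|\nabla g\|^2$. So $R\phi_1$ is not controllable in time $T$ when $R$ is large.

4. *Theorem 3 fails for linear $\varpi$.* On an interval, take $B=\langle\cdot,\phi_j\rangle\sum_ke^{-\lambda_k}\phi_k$. Controllability in time $T<1$ forces $\langle\psi_0,\phi_k\rangle=O(e^{-(1-T)\lambda_k})$.

We do not claim that the potentials (2) are generic. Eigenfunctions that vanish on an edge are covered only by Theorem 3.

### Method

A control oscillating at frequency $\omega$ acts at second order through the operator $\mu A(A^2+\omega^2)^{-1}\mu$. We build $w$ so that this operator is close to multiplication by a function that we select by choosing $\omega$. One control thereby imitates many.

Using different frequency bands to recover different lost directions is an idea from [5]. We combine it with a time iteration in the spirit of [7, 1]; see also [8]. The exponential conjugation in Section 7 is related to those in [9, 4, 10].

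## 2. Preliminaries

Constants $C$ may depend on the fixed data, such as $\Omega$, $B$ and $\phi$. Let $V\subset H^1$ be the form domain of $A$. It is stable under multiplication by Lipschitz functions. On a graph, derivatives and $C^2$ norms are taken edge by edge.

For $\Lambda\ge1$, let $E_\Lambda=\operatorname{span}\{\phi_k:\lambda_k\le\Lambda\}$ and $N(\Lambda)=\dim E_\Lambda$. We use four facts.

- **(F1)** $N(\Lambda)\le C\Lambda^{3/2}$ and $\lambda_k\le Ck^2$, by Weyl's law. On a graph, Dirichlet–Neumann bracketing gives $N(\Lambda)=|\Omega|\sqrt\Lambda/\pi+O(1)$.
- **(F2)** $\|\xi\|_{C^2}\le C\Lambda^2\|\xi\|$ for $\xi\in E_\Lambda$. This follows from elliptic regularity and $H^4\subset C^2$.
- **(F3)** Heat equations with bounded potentials preserve nonnegativity. If $0\ne f\ge0$ and $t>0$, then $e^{-tA}f>0$ a.e.
- **(F4)** If $\phi$ has full support, then $\|\phi\xi\|\ge e^{-C\sqrt\Lambda}\|\xi\|$ for $\xi\in E_\Lambda$.

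To prove (F4) on a domain, take a ball $\mathcal O$ on which $|\phi|$ is bounded below. Then apply the spectral inequality $\|\xi\|\le Ce^{C\sqrt\Lambda}\|\xi\|_{L^2(\mathcal O)}$, valid on $E_\Lambda$ for both boundary conditions [11, 12].

On a graph, $\phi$ is a nonzero solution of $-\phi''=\lambda\phi$ on each edge. Hence $|\{|\phi|<\delta\}|\le C\delta$. By (F2), this set carries at most half of $\|\xi\|^2$ when $\delta=c\Lambda^{-4}$ with $c$ small. This proves (F4).

### Expansion near the target

Put $\tilde A=A-\lambda$, $S(t)=e^{-t\tilde A}$ and $y=e^{\lambda t}\psi$. Then
$$y'+\tilde Ay+uBy=0,\tag{4}$$
and the aim is to reach the equilibrium $\phi$. It suffices to reach it in time at most $T$.

For a control $u$ on $[0,t]$, let $U_u$ be the map $y(0)\mapsto y(t)$. Set
$$Z_1(u)=-\int_0^tu(t_1)S(t-t_1)B\phi\,dt_1,$$
$$Z_2(u)=\int_0^t\!\!\int_0^{t_1}u(t_1)u(t_2)S(t-t_1)BS(t_1-t_2)B\phi\,dt_2\,dt_1.$$
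For bounded $t$ and $\|u\|_\infty\le1$, iterating Duhamel's formula gives
$$\|U_u-S(t)\|\le C\|u\|_\infty,\quad\|Z_k(u)\|\le C\|u\|_\infty^k,\quad U_u\phi=\phi+Z_1(u)+Z_2(u)+O(\|u\|_\infty^3).\tag{5}$$
In particular,
$$U_u(\phi+z)=\phi+S(t)z+Z_1(u)+O(\|u\|_\infty^2+\|u\|_\infty\|z\|).\tag{6}$$

### Step controls

For a polynomial $q(X)=\sum_{r<R}q_rX^r$, put $|q|_1=\sum|q_r|$. This norm is submultiplicative. Given $\delta>0$, define $u$ on $[0,R\delta]$ by $u(t)=-q_r/\delta$ when $R\delta-t\in(r\delta,(r+1)\delta)$. Then
$$\|u\|_\infty\le|q|_1/\delta,\qquad Z_1(u)=\Phi(\tilde A)B\phi,\qquad\Phi(\nu)=q(e^{-\delta\nu})\int_0^1e^{-\delta\nu t}dt.\tag{7}$$

### Iteration

**Lemma 4.** *Let $\sigma>0$. Suppose that for every large $L$ there is $t_L>0$ with the following property, where $\varepsilon=e^{-L}$. To each $z$ with $\|z\|\le\varepsilon$ one can assign, continuously in $z$, a control $u\in L^\infty(0,t_L)$ and a number $c$ such that*
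$$\|u\|_\infty\le\varepsilon^\sigma,\qquad|c-1|\le\sqrt\varepsilon,\qquad\|c^{-1}U_u(\phi+z)-\phi\|\le\varepsilon^{5/4}.\tag{8}$$
*Suppose also that $\sum_{k\ge0}t_{(5/4)^kL}\to0$ as $L\to\infty$.*

*Let $T>0$ and let $L$ be large. Then each $y_0$ with $\|y_0-\phi\|\le e^{-L}$ can be steered to $c_*(y_0)\phi$ in time $T$, with $\|u\|_\infty\le e^{-\sigma L}$. The function $c_*$ is continuous, with values in $[0.9,1.1]$. If always $c=1$, then $c_*=1$.*

*Proof.* Apply the hypothesis with $L_k=(5/4)^kL$ and $z=y_k-\phi$, and set $y_{k+1}=c_k^{-1}U_{u_k}y_k$. The concatenated control has duration $T_*\le T$ and is bounded by $e^{-\sigma L}$.

After step $k$ the state is $c_0\cdots c_k\,y_{k+1}$. The factors $c_k$ are continuous in $y_0$. Their product converges uniformly to a function $c_*$, which is close to $1$ for large $L$. The solution is continuous on $[0,T_*]$, so it equals $c_*(y_0)\phi$ at $T_*$. Extend the control by zero. ∎

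When $c=1$, the choice $e^{-L}=\|y_0-\phi\|$ gives (3).

## 3. Proof of Theorem 3

Replace $\varpi(\nu)$ by $\nu^{2/3}+\int_\nu^{\nu+1}\varpi$. The hypotheses persist, and $\varpi$ is now continuous and strictly increasing. For a small constant $\kappa>0$ and large $L$, define $\Lambda$ by $\varpi(\Lambda)=\kappa L$. Let $N=N(\Lambda)$, and let $P$ be the orthogonal projection onto $E_\Lambda$.

By (F1), $N\le C\sqrt\Lambda$, and each interval of length $2$ contains $O(1)$ eigenvalues. So, for $k\le N$,
$$\prod_{l\le N,\ l\ne k}|\lambda_k-\lambda_l|\ge e^{-C\varpi(\Lambda)}.$$
The nodes $X_k=e^{-(\lambda_k-\lambda_j)/\Lambda}$, $k\le N$, lie in $[1/e,e]$ and satisfy $|X_k-X_l|\ge|\lambda_k-\lambda_l|/(e\Lambda)$. Their Lagrange basis polynomials therefore have $|\cdot|_1$-norm at most
$$(C\Lambda)^Ne^{C\varpi(\Lambda)}\le e^{C'\varpi(\Lambda)}.$$

Use (7) with $\delta=1/\Lambda$ and $R=N$. The integral in (7) is at least $1/2$ for $\nu\le\Lambda$. Interpolation and the coupling bound give a control $u$, linear in $z$, with
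$$P\big(S(N/\Lambda)z+Z_1(u)\big)=0,\qquad\|u\|_\infty\le e^{C_0\varpi(\Lambda)}\|z\|\le\varepsilon^{1-C_0\kappa}.$$
Here $C_0$ is independent of $\kappa$. Choose $\kappa$ so that $C_0\kappa\le\min(1-\sigma,1/4)$. By (6), $PU_u(\phi+z)=\phi+O(\varepsilon^{3/2})$.

Now let the system evolve freely for time $2L/\Lambda$. This multiplies the remaining modes by $O(\varepsilon^2)$. So (8) holds with $c=1$ and $t_L\le3L/\Lambda$.

Finally, let $\Lambda_k$ correspond to $(5/4)^kL$. The numbers $\varpi(\Lambda_k)$ form a geometric sequence of ratio $5/4$, so
$$\sum_k\frac{\varpi(\Lambda_k)}{\Lambda_k}=\int_{\Lambda_0}^\infty\sum_{k:\Lambda_k\le\nu}\varpi(\Lambda_k)\frac{d\nu}{\nu^2}\le5\int_{\Lambda_0}^\infty\frac{\varpi(\nu)}{\nu^2}d\nu.$$
This tends to $0$ as $L\to\infty$, and Lemma 4 applies. ∎

## 4. Construction of the potential

On a domain, let $\Omega^\circ=\Omega$ and let $x$ be the first coordinate. On a graph, let $\Omega^\circ$ be the union of the open edges and let $x$ be arclength on each edge.

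We define $w$ as a sum of blocks $w_n$. The parameters of block $n$ are
$$s=4^n,\qquad K=e^s,\qquad H=\exp(s^{0.99}),\qquad D=\exp(s^{0.95}),$$
$$\theta=\exp(-s^{0.62}),\qquad M=\lfloor s^{1.55}\rfloor,\qquad h=s^{-0.6}.$$
All estimates below are for large $n$. We use throughout that, **in the list $s,\ \theta^{-1},\ D,\ H,\ K$, each term eventually exceeds every fixed power of the preceding one.**

### Odd blocks

These are used for large motions. Fix a countable set $\mathcal F\subset C_c^\infty(\Omega^\circ)$ that is uniformly dense in $C_c(\Omega^\circ)$. For odd $n$, choose $G_n\in\mathcal F\cup\{0\}$ with $\|G_n\|_{C^1}\le n$, so that each element of $\mathcal F$ occurs infinitely often. Set
$$w_n=\frac HK\,G_n\sin(Kx).$$

### Even blocks

These are used for exact local control. Define functions $f_l$, $l\ge1$, by
$$f_{2r-1}=-f_{2r}=\phi_j\phi_k\qquad\text{when }r=2^{j-1}(2k-1).$$
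By (F1) and (F2), $\|f_l\|_{C^2}\le Cl^8$.

Let $\Gamma$ be the $M\times M$ matrix with entries $\Gamma_{lm}=\operatorname{sech}((l-m)h)$. The identity $\operatorname{sech}t=\frac12\int_{\mathbb R}e^{it\nu}\operatorname{sech}(\pi\nu/2)\,d\nu$ gives, for $\mathbf c\in\mathbb R^M$,
$$\mathbf c^{\mathsf T}\Gamma\mathbf c\ge\frac12e^{-\pi^2/(2h)}\int_{-\pi/h}^{\pi/h}\Big|\sum_mc_me^{imh\nu}\Big|^2d\nu\ge e^{-5/h}|\mathbf c|^2.$$
Define
$$\rho_m=1+\theta\sum_{l\le M}(\Gamma^{-1})_{ml}f_l.$$
Then $\|\rho_m-1\|_{C^2}\le C\theta e^{5/h}M^9\le1/2$. Moreover,
$$\sum_m\Gamma_{lm}\rho_m=r_l:=b_l+\theta f_l,\qquad b_l=\sum_m\Gamma_{lm}\in[1,M].\tag{9}$$
In particular $\|r_l\|_\infty\le M+1$.

Choose $\chi\in C_c^\infty(\Omega^\circ;[0,1])$, equal to $1$ outside a set of measure $C/D$, with $\|\chi\|_{C^2}\le CD^2$. Set
$$g_m=\chi\sqrt{\rho_m},\qquad k_m=Ke^{mh/2},\qquad w_n=\frac HK\sum_{m=1}^Mg_m\sin(k_mx).$$
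Since $Mh\le s^{0.95}$, we have
$$K^2\le k_m^2\le K^2D,\qquad|k_m-k_{m'}|\ge Kh/2\quad(m\ne m'),\qquad\|g_m\|_{C^2}\le CD^2.\tag{10}$$

### The sum

For both parities,
$$\|w_n\|_\infty\le HD/K,\qquad\|\nabla w_n\|_\infty\le HD.\tag{11}$$
Choose $n_0$ so that all the above holds for $n\ge n_0$, and define $w=\sum_{n\ge n_0}w_n$. By (11), $\|w_n\|_{C^{0,\alpha}}\le CHDK^{\alpha-1}$. So the series converges in $C^{0,\alpha}$ for every $\alpha<1$.

From now on $B=\mu$. By rescaling $u$ we may assume $a=1$ in (2); the constant this introduces in (3) is absorbed by starting from a slightly larger $\sigma$. Write $\mu=\mu^<+w_n+\mu^>$, where $\mu^>=\sum_{n'>n}w_{n'}$. Since $4^{-0.99}<1/3$ and the next value of $K$ is $K^4$,
$$\|\mu^<\|_{W^{1,\infty}}\le H^{1/3},\qquad\|\mu^>\|_\infty\le K^{-3}.\tag{12}$$

## 5. Elementary controls

In this section $n$ is large and even. Set
$$\Lambda=s^{1.02},\qquad\tau=s^{-0.01},$$
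and let $P$ be the orthogonal projection onto $E_\Lambda$. Note that $P\phi=\phi$.

**Lemma 5.** *For $l\le M$, put*
$$\omega=k_l^2,\qquad\gamma(\nu)=\frac{\omega^2\nu}{\nu^2+\omega^2},\qquad Y=\frac{H^2\omega}{4K^2}.$$
*Then*
$$\big\|P\big(Y^{-1}\mu\gamma(\tilde A)\mu\phi-r_l\phi\big)\big\|\le D^{-1/3}.$$

*Proof.* Fix a unit vector $\xi\in E_\Lambda$.

*Only block $n$ matters.* The function $\gamma$ is $1$-Lipschitz on $\mathbb R$, so $\|\gamma(\tilde A)-\gamma(A)\|\le\lambda$. Also $0\le\gamma(\nu)\le\min(\nu,\omega)$ for $\nu\ge0$. Thus $[f,g]=\langle\gamma(A)f,g\rangle$ is a nonnegative form. It satisfies $[f,f]\le\omega\|f\|^2$, and $[f,f]\le\|\nabla f\|^2$ for $f\in V$.

Let $f\in\{\phi,\xi\}$. By (10)–(12), the associated seminorms of $\mu^<f$, $w_nf$ and $\mu^>f$ are at most $H^{1/3}D$, $HD^2$ and $1$, respectively. By Cauchy–Schwarz,
$$\langle\mu\gamma(\tilde A)\mu\phi,\xi\rangle=[w_n\phi,w_n\xi]+O(H^{4/3}D^3).$$

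*Computation of the block.* The function $q_m=g_m\phi\sin(k_mx)$ belongs to $C_c^\infty(\Omega^\circ)$. By (10), $\|(A-k_m^2)q_m\|\le KD^C$. Since $\gamma$ is $1$-Lipschitz, the spectral theorem gives $\|(\gamma(A)-\gamma(k_m^2))q_m\|\le KD^C$. Therefore
$$[w_n\phi,w_n\xi]=\frac{H^2}{K^2}\sum_{m,m'}\gamma(k_m^2)\int g_mg_{m'}\phi\xi\,\sin(k_mx)\sin(k_{m'}x)+O(H^2D^C/K).$$

Write each product of sines as a difference of cosines. Every nonzero frequency has modulus at least $Kh/2$. One integration by parts, with (F2), bounds the corresponding integral by $D^C/K$. Since $\gamma(k_m^2)\le K^2D$, these terms also contribute $O(H^2D^C/K)$.

The nonoscillating terms have $m=m'$ and carry a factor $1/2$. We have $\gamma(k_m^2)=\frac\omega2\Gamma_{lm}$, so (9) gives
$$[w_n\phi,w_n\xi]=Y\int\chi^2r_l\phi\xi+O(H^2D^C/K).$$
Removing $\chi^2$ changes the integral by $O(MD^{-1/2})$. Divide by $Y\ge H^2/4$ to conclude. ∎

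**Lemma 6.** *There are controls $p_1,\dots,p_M$ on $[0,1/D]$ such that*
$$\|p_l\|_\infty\le K^2,\qquad\|Z_1(p_l)\|\le C_rK^{-r}\ \text{ for every }r,\qquad\|P(Z_2(p_l)-r_l\phi)\|\le2D^{-1/3}.$$

*Proof.* Keep the notation of Lemma 5, and complexify $L^2$. Put $R_\omega=(\tilde A+i\omega)^{-1}$. Then $\|R_\omega\|\le1/\omega$ and $\operatorname{Re}R_\omega=\omega^{-2}\gamma(\tilde A)$. For $f\in C_c^\infty(0,1/D)$, integration by parts gives
$$I_\omega[f](t):=\int_0^tS(t-t_1)e^{i\omega t_1}f(t_1)\,dt_1=R_\omega\big(e^{i\omega t}f(t)-I_\omega[f'](t)\big).\tag{13}$$

Fix a real $\eta\in C_c^\infty(0,1)$ with $\int\eta^2=1$. Let
$$f(t)=\eta(Dt),\qquad u(t)=f(t)\cos\omega t,\qquad p_l=\omega\sqrt{2D/Y}\;u.$$
Then $\|p_l\|_\infty\le CK^2D/H\le K^2$.

At $t=1/D$ the boundary term in (13) vanishes. Applying (13) $r$ times gives $\|Z_1(u)\|\le C_r(D/\omega)^r\le C_rK^{-r}$. Since $r$ is arbitrary, the bound on $Z_1(p_l)$ follows.

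Applying (13) twice gives $I_\omega[f](t)=e^{i\omega t}f(t)R_\omega+O(D\omega^{-2})$. Hence
$$Z_2(u)=\frac12\operatorname{Re}\int_0^{1/D}f(t)^2(1+e^{2i\omega t})\,S(1/D-t)\,\mu R_\omega\mu\phi\,dt+O(\omega^{-2}).$$
By (13), $\|I_{2\omega}[f^2]\|\le C/\omega$. So the term containing $e^{2i\omega t}$ is also $O(\omega^{-2})$. Multiplying by $2D\omega^2/Y$, we obtain
$$Z_2(p_l)=\Big(\int_0^1\eta(t)^2S\big((1-t)/D\big)\,dt\Big)Y^{-1}\mu\gamma(\tilde A)\mu\phi+O(D/H^2).$$
The last bound now follows from Lemma 5 and
$$\|(S(t)-I)P\|\le C\Lambda t\qquad(0\le t\le1).\tag{14}$$
∎

These pulses all push in the direction $+\phi$. For Theorem 2 we need a control that moves along $\phi$ with either sign.

**Lemma 7.** *Under the projection hypothesis of Theorem 2, there is a control $p_0$ on $[0,\tau]$ with*
$$\|p_0\|_\infty\le D,\qquad\|Z_1(p_0)-\phi\|\le\theta^3.$$

*Proof.* Put $d=\lceil s^{0.9}\rceil$, $\delta=\tau/(2d)$ and $\nu_0=s^{0.42}$. Let $\Sigma$ be the set of nonzero eigenvalues of $\tilde A$ below $\nu_0$. By (F1), $\#\Sigma\le Cs^{0.63}<d$. With $\mathsf T_d$ the Chebyshev polynomial, define
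$$q(X)=\frac{\mathsf T_d(e^{\delta\nu_0}X)}{\mathsf T_d(e^{\delta\nu_0})}\prod_{\nu\in\Sigma}\frac{X-e^{-\delta\nu}}{1-e^{-\delta\nu}}.$$
Let $u$ be the step control of (7), with $R=2d$.

For $\nu\in\Sigma$ we have $|\nu|\ge c>0$ and $|\delta\nu|\le1$. So each linear factor has $|\cdot|_1$-norm at most $C/\delta$, and their product has norm at most $\exp(Cs^{0.63}\log s)$. The Chebyshev recurrence gives $|\mathsf T_d|_1\le3^d$. Hence $\|u\|_\infty\le\exp(Cs^{0.9})$.

The multiplier $\Phi$ in (7) equals $1$ at $0$ and vanishes on $\Sigma$. Since $\cosh\sqrt t\le e^t$ for $t\ge0$,
$$\mathsf T_d(e^{\delta\nu_0})\ge\cosh\big(d\sqrt{\delta\nu_0}\big)\ge\cosh(s^{0.655}/2).$$
As $|\mathsf T_d|\le1$ on $[0,1]$, it follows that $|\Phi(\nu)|\le\exp(-s^{0.65})$ for $\nu\ge\nu_0$. Thus $Z_1(u)=b\phi+O(\exp(-s^{0.65}))$. Take $p_0=u/b$. ∎

## 6. The local step and the proof of Theorem 2

**Proposition 8.** *Let $\phi$ have full support and let $0<\sigma<1/2$. Then the hypotheses of Lemma 4 hold, with $t_L\le CL^{-0.01}$. Under the projection hypothesis of Theorem 2, they hold with $c=1$.*

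Together with Lemma 4, this proves Theorem 2.

*Proof.* Fix $0<\kappa\le1/50$ with $1/2-3\kappa\ge\sigma$. For large $L$, choose the even $n$ with $\kappa L/16<s\le\kappa L$. Then
$$\varepsilon^{-\kappa/16}\le K\le\varepsilon^{-\kappa}.\tag{15}$$

For $1\le l\le M$, set $v_l=PS((M-l)/D)Z_2(p_l)$. By Lemma 6 and (14),
$$\|v_l-P(r_l\phi)\|\le\theta^3.$$
We treat the two assertions together.

- For the first assertion, set $p_0=0$ on $[0,\tau]$ and $v_0=\phi$.
- For the second, take $p_0$ from Lemma 7 and set $v_0=PS(M/D)Z_1(p_0)$.

In both cases $\|v_0-\phi\|\le C\theta^3$.

**Step 1: the convex hull of $\pm v_0,v_1,\dots,v_M$ contains the ball of radius $\theta^2$ in $E_\Lambda$.**

By the separation theorem, it suffices to show that each unit vector $\xi\in E_\Lambda$ has inner product at least $\theta^2$ with one of these vectors. If $|\langle\phi,\xi\rangle|\ge2\theta^2$, one of $\pm v_0$ works.

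Otherwise, write $\phi=\sum_{j\le J}a_j\phi_j$ and $\xi=\sum_{k\le N}\xi_k\phi_k$. Here $J$ is fixed and $N=N(\Lambda)\le Cs^{1.53}$. By (F4),
$$\sum_{j,k}a_j\xi_k\int\phi_j\phi_k\,\phi\xi=\|\phi\xi\|^2\ge\exp(-Cs^{0.51}).$$
So $\int f_l\phi\xi\ge\theta^{1/2}$ for some $l\le2^{J+1}N\le M$. By (9),
$$\langle v_l,\xi\rangle\ge\theta^{3/2}-2M\theta^2-\theta^3\ge\theta^2.$$

**Step 2: choice of the control.**

By Step 1, each $\pm\phi_k$ with $k\le N$ is a nonnegative combination of $\pm v_0,v_1,\dots,v_M$, with coefficient sum $\theta^{-2}$. Fix these representations. Any vector of $E_\Lambda$ is then represented by splitting its coordinates into positive and negative parts.

For $\|z\|\le\varepsilon$, this gives $\alpha_0\in\mathbb R$ and $\alpha_1,\dots,\alpha_M\ge0$, continuous in $z$, with
$$PS(\tau+M/D)z+\sum_{l=0}^M\alpha_lv_l=0,\qquad\sum_{l=0}^M|\alpha_l|\le C\sqrt N\theta^{-2}\varepsilon\le D\varepsilon.\tag{16}$$
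Let $u$ be the concatenation, in this order, of
$$u_0=\alpha_0p_0,\qquad u_1=\sqrt{\alpha_1}\,p_1,\qquad\dots,\qquad u_M=\sqrt{\alpha_M}\,p_M.$$
Put $\varrho=K^3\sqrt\varepsilon$. Then $\|u_0\|_\infty\le\varrho^2$ and $\|u\|_\infty\le\varrho\le\varepsilon^\sigma$.

**Step 3: the low modes.**

Let $d_l=U_{u_l}\phi-\phi$. Lemma 6 with $r$ large, together with (15), gives $\|Z_1(u_l)\|\le\varepsilon^2$ for $l\ge1$. So (5) yields $d_l=O(\varrho^2)$ for all $l$, and
$$d_0=\alpha_0Z_1(p_0)+O(\varrho^3),\qquad d_l=\alpha_lZ_2(p_l)+O(\varrho^3)\quad(l\ge1).$$
Let $U_{>l}$ be the propagator of the pieces after $u_l$. Linearity in the state gives the exact identity
$$U_u(\phi+z)=\phi+U_uz+\sum_{l=0}^MU_{>l}d_l.$$
By (5), each propagator on the right differs from the free one by $O(\varrho)$. Using (16), we obtain
$$PU_u(\phi+z)=c\phi+O(M\varrho^3),$$
where $c=1-\alpha_0$ for the first assertion and $c=1$ for the second. By (15), $|c-1|\le\sqrt\varepsilon$ and $M\varrho^3\le K^{10}\varepsilon^{3/2}\le\varepsilon^{1.3}$.

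**Step 4: the high modes.**

Append the zero control for time $\tau$. The state has norm $O(1)$, and
$$\|S(\tau)(I-P)\|\le C\exp(-s^{1.01})\le\varepsilon^2.$$
So the final state is $c\phi+O(\varepsilon^{1.3})$, which gives (8). The total time is $2\tau+M/D\le CL^{-0.01}$, which gives the summability condition of Lemma 4. ∎

## 7. Large motions and the proof of Theorem 1

Assume now that $\mu$ has no zero, so that it has constant sign. The odd blocks let the scalar control imitate any bounded potential.

**Lemma 9.** *Let $Q\in L^\infty(\Omega)$, $y_0\in L^2$ and $T,\delta>0$. There is a control for which the solution of (4) starting at $y_0$ satisfies*
$$\sup_{0\le t\le T}\big\|y(t)-e^{-t(\tilde A-Q)}y_0\big\|<\delta.$$

*Proof.* Choose a constant $\bar u$ with $Q+\bar u\mu\ge0$. This function is a bounded a.e. limit of squares of elements of $\mathcal F$. By Duhamel's formula and dominated convergence, it suffices to treat $Q=g^2-\bar u\mu$ with $g\in\mathcal F$.

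Let $n\to\infty$ through the odd indices with $G_n=g$. Use the control $u=\bar u+v$, where
$$\beta(t)=\frac2H\sin(K^2t),\qquad v=-\beta'-K^2\beta.$$
Then $|v|\le4K^2/H$ and $|\int_0^tv|\le6/H$.

*Conjugation.* Define
$$W=\beta w_n-\mu^<\int_0^tv,$$
$$F=2g\sin(K^2t)\cos(Kx),\qquad F_1=2(\partial_xg)\sin(K^2t)\cos(Kx).$$
By (11) and (12), with errors measured in $L^\infty((0,T)\times\Omega)$,
$$W=o(1),\qquad\nabla W=F\,\nabla x+o(1),$$
$$\partial_tW+v\mu=-K^2\beta w_n+v\mu^>=\partial_xF-F_1+o(1).$$

The function $W$ is Lipschitz in space and smooth in time, and $W(0)=0$. So $\zeta=e^{-W}y$ belongs to $L^2(0,T;V)\cap H^1(0,T;V')$, and $\zeta(0)=y_0$. Put $Q_0=\bar u\mu-\lambda$. Testing (4) with $e^{-W}f$, for $f\in V$, gives
$$\langle\zeta',f\rangle+\int(\nabla\zeta+\zeta\nabla W)\cdot(\nabla f-f\nabla W)+\int(Q_0+\partial_tW+v\mu)\zeta f=0.$$
Insert the estimates above and integrate $\partial_xF$ by parts. There are no boundary terms, since $g\in C_c^\infty(\Omega^\circ)$. We obtain
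$$\langle\zeta',f\rangle+\int(\nabla\zeta\cdot\nabla f+Q_0\zeta f)=\int\big(2F\partial_x\zeta+(F^2+F_1)\zeta\big)f+o(1)\|\zeta\|_V\|f\|_V.\tag{17}$$
The coefficients are bounded uniformly in $n$. The energy estimate therefore bounds $\zeta$, uniformly in $n$, in
$$L^\infty(0,T;L^2)\cap L^2(0,T;V)\cap H^1(0,T;V').$$

*Passage to the limit.* Let $\bar y(t)=e^{-t(\tilde A-Q)}y_0$ and $e_n=\zeta-\bar y$. By the Aubin–Lions lemma, $(e_n)$ is relatively compact in $L^2((0,T)\times\Omega)$.

In the weak-$*$ topology of $L^\infty$, we have $F\to0$, $F_1\to0$ and $F^2\to g^2$. Hence
$$\mathcal R_n=2F\partial_x\bar y+(F^2-g^2+F_1)\bar y$$
tends weakly to zero in $L^2((0,T)\times\Omega)$. It follows that $J_n(t)=\int_0^t\langle\mathcal R_n,e_n\rangle$ tends to zero for each $t$. The convergence is uniform, because $|J_n(t)-J_n(t')|\le C|t-t'|^{1/2}$.

Subtract the equation of $\bar y$ from (17), take $f=e_n$, and absorb the first-order term by Young's inequality. This gives
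$$\|e_n(t)\|^2\le C\int_0^t\|e_n\|^2+2|J_n(t)|+o(1).$$
By Gronwall's lemma, $e_n\to0$ in $C([0,T];L^2)$. Since $W\to0$ uniformly, $y\to\bar y$ in the same space. ∎

For $Q\in L^\infty$, we have $e^{-t\tilde A+Q}y_0\to e^Qy_0$ as $t\downarrow0$. To see this, expand in the Dyson series with respect to $Q$ and use the strong continuity of $S$. Applying Lemma 9 to $Q/t$ on $[0,t]$ gives:

**(M)** *For every $y_0\in L^2$ and $Q\in L^\infty$, one can steer $y_0$ arbitrarily close to $e^Qy_0$ in arbitrarily short time.*

### Proof of Theorem 1

Since $T$ is arbitrary, it suffices to reach $\phi$ in a fixed multiple of $T$.

**Step 1: a neighbourhood of $\phi/2$ can be steered to $\phi$.**

Proposition 8 and Lemma 4 give an open ball $\mathcal B$ about $\phi$ and a continuous function $c_*:\mathcal B\to[0.9,1.1]$. Define
$$\mathcal C=\{y:\langle y,\phi\rangle>0,\ y/\langle y,\phi\rangle\in\mathcal B\},\qquad\mathsf c(y)=\langle y,\phi\rangle\,c_*\big(y/\langle y,\phi\rangle\big).$$
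The set $\mathcal C$ is open and $\mathsf c$ is continuous on it. By linearity in the state, each $y\in\mathcal C$ can be steered to $\mathsf c(y)\phi$ in time $T$.

Apply Lemma 9 with $y_0=\phi/2$ and the constant $Q=(\log4)/T$. The limiting trajectory $4^{t/T}\phi/2$ is a compact subset of $\mathcal C$ and runs from $\phi/2$ to $2\phi$. So some control produces a trajectory in $\mathcal C$ with
$$\mathsf c(y(0))<1<\mathsf c(y(T)).$$
With the same control, this remains true for all initial states in an open neighbourhood $\mathcal N$ of $\phi/2$. For each such state, stop at a time when $\mathsf c(y(t))=1$, and then steer to $\mathsf c(y(t))\phi=\phi$. The total time is at most $2T$.

**Step 2: part (a).**

Suppose $y_0\phi>0$ a.e. Truncate the positive function $\phi/(2y_0)$ to take values in $[1/R,R]$, and write the result as $e^{Q_R}$. By dominated convergence, $e^{Q_R}y_0\to\phi/2$ in $L^2$ as $R\to\infty$.

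By (M), some control sends $y_0$ into $\mathcal N$ in time at most $T$. The same control sends a neighbourhood of $y_0$ into $\mathcal N$. With Step 1, this proves (a).

**Step 3: part (b).**

Let $\phi=\phi_1$ and suppose $y_0^+\ne0$. By (F3), $S(T)y_0^+>0$ a.e. By Step 2 and the continuity of $S(T)$, a neighbourhood $\mathcal N'$ of $y_0^+$ can be steered to $\phi_1$ in time $4T$.

Take $Q=-R\,\mathbf 1_{\{y_0<0\}}$. Then $e^Qy_0\to y_0^+$ as $R\to\infty$. So (M) steers $y_0$ into $\mathcal N'$ in time at most $T$, and from there we reach $\phi_1$.

Conversely, if $y_0\le0$, then (F3) gives $y(t)\le0$ for every control, so $\phi_1$ cannot be reached. ∎
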